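\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Pol}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[On the sub-Riemannian Monge problem]{On the sub-Riemannian Monge problem and the cut locus of compact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Brenier--McCann theorem does not extend to all complete sub-Riemannian manifolds. We construct a smooth, complete structure on some $\R^n$ and two compactly supported probability measures, the first one absolutely continuous, for which the Monge problem with cost $d^2$ has no solution. The optimal plan is unique, and it splits the mass of almost every point into two halves. The same happens for every strictly convex increasing function of the distance, and the structure can be taken equiregular.

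This follows from a statement on cut points. There is a compact set $F$ such that every point of a set of positive measure has exactly two nearest points in $F$. The two are exchanged by an isometry fixing the given point, as in the symmetry argument of Rizzi and Serres for free step two Carnot groups.

The problem remains open for real-analytic structures, and for Carnot groups.
\end{abstract}

\maketitle

\section{Introduction}

We begin by fixing the terminology, for which we refer to \cite{ABB,Rif}. Let $X_1,\dots,X_m$ be smooth, pointwise independent vector fields on a connected manifold $M$, whose iterated brackets span every tangent space. A Lipschitz curve $\gamma$ is \emph{horizontal}, with \emph{control} $u$, if $\dot\gamma=\sum_i u_iX_i(\gamma)$ almost everywhere. Its length is $L(\gamma):=\int|u|\,dt$. Minimizing the length between two points gives the \emph{sub-Riemannian distance} $d$. The integer $m$ is the \emph{rank}. The structure is \emph{equiregular} if, for each $j$, the brackets of length at most $j$ span a space of constant dimension.

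Let $\mu,\nu$ be compactly supported probability measures on $M$. The \emph{Monge problem} for a continuous cost $c\geq0$ is
\begin{equation}\label{eq:monge}
\text{minimize}\quad \int_M c(q,T(q))\,d\mu(q)\quad\text{among Borel maps with } T_\sharp\mu=\nu .
\end{equation}
In Kantorovich's relaxation one minimizes $\int c\,d\pi$ among \emph{plans}, that is, measures $\pi$ on $M\times M$ with marginals $\mu$ and $\nu$. If $\mu$ has no atoms, the two infima are equal \cite{Pra}. In that case \eqref{eq:monge} has a solution if and only if some optimal plan is concentrated on the graph of a map.

For $c=d^2$ and $\mu$ absolutely continuous, \eqref{eq:monge} has a unique solution in Euclidean spaces \cite{Bre} and on Riemannian manifolds \cite{McC}. Ambrosio and Rigot proved the same in the Heisenberg groups \cite{AR}. By the work of Agrachev and Lee \cite{AL} and of Figalli and Rifford \cite{FR}, the result holds on a complete sub-Riemannian manifold whenever $d$ is locally Lipschitz in charts off the diagonal (see also \cite[Ch.~3]{Rif}). This covers the structures of step two and those without non-trivial abnormal minimizers. Further positive results concern structures of rank two in dimension four \cite{Bad}, and essentially non-branching spaces with a measure contraction property \cite{CM}. The question left open by these works is whether \emph{any} assumption is needed, besides completeness.

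Several properties used in these proofs are now known to fail in general. Geodesics can branch \cite{MR,RSS,RST}, and measure contraction can fail \cite{BR,RZ}. The Sard conjecture is also false \cite{LRT,WZ}. None of these facts decides the Monge problem, for which one needs a \emph{single} optimal plan to branch from a set of positive measure. To our knowledge, no counterexample to existence or to uniqueness has appeared.

\subsection{Summary of the results}

We answer the question by a counterexample. On a smooth, complete sub-Riemannian manifold of rank $4$, diffeomorphic to some $\R^n$, we find compact sets $K$ and $F$ with the following properties.
\begin{itemize}
\item The set $K$ has positive Lebesgue measure, and each of its points has exactly two nearest points in $F$ (Theorem~\ref{t:cut}).
\item If $\mu$ is the normalized Lebesgue measure on $K$, there is a compactly supported $\nu$ such that \eqref{eq:monge} has no solution for $c=d^p$, for any $p>1$ (Theorem~\ref{t:monge}).
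\end{itemize}
Both phenomena also occur for an equiregular structure (Theorem~\ref{t:equi}).

The reflection symmetry of our example follows an idea of Rizzi and Serres \cite{RS}. If an isometry fixes the endpoints of a minimizing curve but moves the curve, then there is a second minimizer, and the endpoint is a cut point. In free step two groups, they obtain in this way a set of cut points of codimension $2$. The argument only reaches points with a non-trivial stabilizer in the isotropy group of the origin. Here we consider the distance from a set instead. In our structure \emph{every} point $q$ is fixed by a reflection $\iota_q$. We choose a curve issuing from $q$ which is moved by $\iota_q$, and we put in $F$ the orbit of its endpoint.

The difficulty is to make sure that no point of $K$ is closer to the orbit chosen for another point. For this we construct a weighted Nikodym set (Proposition~\ref{p:nik}). Sets of positive measure whose points are accessible by lines go back to Nikodym \cite{Nik} and Davies \cite{Dav}, and choosing slopes digit by digit is a familiar device in Kakeya-type constructions, see e.g.\ \cite{Saw}. A set of this kind was used in \cite{AKP} to exhibit a gap in Sudakov's approach to the Monge problem in normed spaces. We need a version which is stable, with a H\"older bound, under perturbations of the lines.

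\section{A structure with many reflections}

Let $\Pol_j$ be the space of real polynomials of degree at most $j$ in a variable $a$. Set $D:=5120$; none of the numerical constants below is meant to be optimal. Let $\HH:=\Pol_{38}\times\Pol_{38}^D\times\Pol_{76}^D$ be the step two group with product
\[
(W,V,Z)\cdot(W',V',Z')=(W+W',\,V+V',\,Z+Z'+VW').
\]
For $P\in\Pol_{38}$ and $1\leq i\leq D$, consider the left-invariant fields
\[
E_0(P):=(P,0,VP),\qquad E_i(P):=(0,Pe_i,0).
\]
They satisfy $[E_i(P),E_0(P')]=(0,0,PP'e_i)$.

Let $M:=\R^2\times\HH$, with points $q=(\tau,x,W,V,Z)$. Fix a non-zero $\chi\in C_c^\infty((0,1))$ with $0\leq\chi\leq1$, and put
\[
\chi_i(\tau):=\chi(\tau-i)\quad(1\leq i\leq D),\qquad \chi_0(\tau):=\chi(\tau-D-2).
\]
These functions have disjoint supports, and that of $\chi_0$ comes last. We equip $M$ with the frame
\begin{equation}\label{eq:frame}
\begin{aligned}
X_1&:=\partial_\tau, &\qquad X_3&:=\sum_{i=1}^DE_i\big(\chi_i(\tau)+\tau^{i-1}(a-x)^{38}\big),\\
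X_2&:=\eta\,\partial_x, & X_4&:=E_0\big(\chi_0(\tau)+(a-x)^{38}\big).
\end{aligned}
\end{equation}
The parameter $0<\eta\leq1/(D+5)$ will be chosen last. \emph{All constants are independent of $\eta$.}

\begin{lemma}\label{l:horm}
The frame \eqref{eq:frame} defines a complete sub-Riemannian structure of rank $4$. This is also true for $\chi=0$.
\end{lemma}
\begin{proof}
The four fields are independent at every point. Let $\mathcal L$ be the $C^\infty(M)$-module generated by them and their iterated brackets. It is closed under brackets, and hence under differentiation in $\tau$ and $x$. Differentiating in $x$, we find that $E_0((a-x)^j)$ and $\sum_i\tau^{i-1}E_i((a-x)^j)$ belong to $\mathcal L$ for $0\leq j\leq37$. Differentiating the sum $D-1,D-2,\dots,0$ times in $\tau$, we isolate each $E_i((a-x)^j)$. In particular $E_i(1)\in\mathcal L$ for $0\leq i\leq D$. We can thus subtract the terms containing $\chi$ from $X_3,X_4$, and treat $j=38$ in the same way. So $\mathcal L$ contains all the $E_i(P)$, whose brackets span the $Z$ directions.

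Along curves of bounded length from a given point, $(\tau,x)$ stays bounded, hence so does $(W,V)$, and hence so does $Z$. Closed balls are therefore compact.
\end{proof}

\subsection{Reflections}

Left translations of $\HH$ preserve the frame. The involution
\[
\iota(\tau,x,W,V,Z):=(\tau,x,-W,V,-Z)
\]
preserves $X_1,X_2,X_3$ and reverses $X_4$. For $q\in M$, let $\iota_q$ be the conjugate of $\iota$ by the left translation by the $\HH$-component of $q$. Then $\iota_q$ is an isometry fixing $q$. It acts on horizontal curves from $q$ by changing the sign of $u_4$.

\subsection{A family of curves}

Define
\[
H(p):=\int_0^1\Big(1-\sqrt{1-p^2\chi(\tau)^2}\Big)d\tau,\qquad g(r):=\max_{|p|\leq1/2}\big(pr-H(p)\big).
\]
The function $H$ is even and smooth, with $H''>0$. Thus $g$ is even, convex and Lipschitz, $g(0)=0$, and $g'=(H')^{-1}$ near $0$. Fix $0<\theta_0\leq1/(10D)$ and $0<c_0\leq1$ such that
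\begin{equation}\label{eq:g}
g'=(H')^{-1},\qquad g''\geq c_0,\qquad |g'|\leq1/D\qquad\text{on }[-2\theta_0,2\theta_0].
\end{equation}
On $\R^D$ we always use the sup norm. The function $G(\alpha):=\sum_{i=1}^Dg(\alpha_i)$ is then $1$-Lipschitz on $\{|\alpha|\leq2\theta_0\}$.

A \emph{crossing curve} is a horizontal curve $\gamma$ which starts in $\{\tau\leq1\}$ and ends in $\{\tau\geq D+3\}$. We write $\Delta\tau$ for its total change in $\tau$, and define its \emph{increments} $(\alpha,\beta)\in\R^D\times\R$ and its \emph{reduced length} by
\[
\alpha_i:=\int\chi_i(\tau)u_3\,dt,\qquad\beta:=\int\chi_0(\tau)u_4\,dt,\qquad L_0(\gamma):=\int\sqrt{u_1^2+u_3^2+u_4^2}\,dt .
\]
For $|\alpha|,|\beta|\leq2\theta_0$, put $\psi_3:=\sum_{i=1}^Dg'(\alpha_i)\chi_i$ and $\psi_4:=g'(\beta)\chi_0$, and consider the unit field
\[
Y_{\alpha,\beta}:=\sqrt{1-\psi_3^2-\psi_4^2}\;X_1+\psi_3X_3+\psi_4X_4 .
\]

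\begin{lemma}\label{l:cal}
Every crossing curve with increments $(\alpha,\beta)$ satisfies
\begin{equation}\label{eq:cal}
L(\gamma)\geq L_0(\gamma)\geq\Delta\tau+G(\alpha)+g(\beta).
\end{equation}
If $|\alpha|,|\beta|\leq2\theta_0$, the unit speed crossing curves which have these increments and realize both equalities are exactly the crossing integral curves of $Y_{\alpha,\beta}$.
\end{lemma}
\begin{proof}
For any $p_0,\dots,p_D\in[-\frac12,\frac12]$, set $\psi_3=\sum_{i\geq1}p_i\chi_i$ and $\psi_4=p_0\chi_0$. Then
\[
\sqrt{u_1^2+u_3^2+u_4^2}\geq\sqrt{1-\psi_3^2-\psi_4^2}\;\dot\tau+\psi_3u_3+\psi_4u_4 .
\]
Integration gives $L_0\geq\Delta\tau+\sum_{i\geq1}(p_i\alpha_i-H(p_i))+p_0\beta-H(p_0)$, and \eqref{eq:cal} follows by maximizing. For small increments the maximum is at $p_i=g'(\alpha_i)$, $p_0=g'(\beta)$, so equality forces $\dot\gamma=Y_{\alpha,\beta}$. Conversely, a crossing integral curve of this field has increments $H'(p_i)$, which are $(\alpha,\beta)$, and realizes the equalities.
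\end{proof}

Given $\bar x\in[0,1]$ and $\varepsilon\in[0,1]$, we write $\mathcal O_j$ for a polynomial, or a vector of polynomials, bounded by $C(|a-\bar x|+\varepsilon)^j$ for all $a\in[0,1]$.

\begin{lemma}\label{l:end}
Let $\gamma$ be a crossing curve with increments $(\alpha,\beta)$, starting at $(\tau,x,W,V,Z)$. Assume that $L(\gamma)\leq\min\{D+5,\Delta\tau+1\}$, and that $|x(t)-\bar x|\leq\varepsilon$ along $\gamma$. Then the $\HH$-component of its endpoint is
\[
\big(W+\beta,\;V+\alpha,\;Z+(V+\alpha)\beta\big)+\mathcal O_{38},
\]
with a constant which is uniform for starting points in a bounded set.
\end{lemma}
\begin{proof}
Let $\alpha(t),\beta(t)$ be the increments up to time $t$. By \eqref{eq:frame}, we have $W(t)=W+\beta(t)+\mathcal O_{38}$ and $V(t)=V+\alpha(t)+\mathcal O_{38}$. Since $\dot Z=V\dot W$, the total change in $Z$ is $\int(V+\alpha(t))\dot\beta(t)\,dt+\mathcal O_{38}$. After reaching $\{\tau\geq D+2\}$ the curve cannot return to $\{\tau\leq D+1\}$, as its length would then be at least $\Delta\tau+2$. Hence $\alpha(t)=\alpha$ whenever $\dot\beta(t)\neq0$.
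\end{proof}

Lemma~\ref{l:end} suggests what to do next. Up to errors, the starting points of the short curves with a given endpoint have $(W,Z)$ on a line, whose slope is the final value of $V$. We should therefore assign a line to each point, in such a way that the other points on it prefer their own lines.

\section{A weighted Nikodym set}

Let $\Omega:=[0,1]\times[0,\theta_0)^D\times[0,\theta_0)^D$, with points $\xi=(w,v,z)$. We assign to $\xi$ a slope $\sigma(\xi)\in\R^D$ and a weight $b(\xi)\in\R$. Set
\[
B:=D/4=1280,\quad R:=2^{40},\quad Q:=2^{18},\quad N:=QR,\quad h:=\frac1{4R},\quad\kappa_k:=\frac1{N(k+1)^2}.
\]
We identify $\R/\Z$ with $[0,1)$ and write $\|\cdot\|$ for the distance to $\Z$. The \emph{grid intervals} are the $[j/N,(j+1)/N)$, and the \emph{grid cubes} are their products. The set
\[
\Pi:=\bigcup_{j=R}^{3R-1}\big[jh,\;jh+h/8\big)\subset[\tfrac14,\tfrac34)
\]
is a union of grid intervals and has measure $1/16$. Divide $\{1,\dots,D\}$ into four blocks of $B$ indices, numbered modulo $4$. The indices in block $k$ are \emph{active} at step $k$.

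\begin{definition}\label{d:good}
For $\varphi\in(\R/\Z)^D$, let $I_k(\varphi)$ be the set of indices $i$, active at step $k$, with $\varphi_i\in\Pi$. We call $\varphi$ \emph{$k$-good} if:
\begin{itemize}
\item[(i)] $\varphi_i\in[1/Q,1-1/Q)$ for all $i$;
\item[(ii)] for active $i\notin I_k(\varphi)$, the grid interval of $\varphi_i$ is not adjacent to $\Pi$;
\item[(iii)] $I_k(\varphi)$ has at least $40$ elements.
\end{itemize}
\end{definition}

Both $I_k(\varphi)$ and goodness depend only on the grid cube of $\varphi$. For uniform $\varphi$, conditions (i) and (ii) fail with probability at most $2D/Q<0.04$ and $4B/Q<0.02$. The cardinality of $I_k$ has mean $80$ and variance $75$, so (iii) fails with probability less than $0.05$ by Chebyshev's inequality. Thus $\varphi$ is good with probability greater than $3/4$.

\subsection{The construction}

Start from $\sigma_0=0$, $b_0=0$, $\delta_0=1$, $\ell_0=\theta_0$. At step $k\geq0$, put
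\[
\theta_k:=\ell_k/\delta_k,\qquad\varphi_k:=\frac{z-\sigma_kw}{\ell_k}\in(\R/\Z)^D,
\]
and then
\[
\sigma_{k+1}:=\sigma_k+\theta_ks_k,\qquad\ell_{k+1}:=\ell_k/N_k .
\]
The vector $s_k\in\R^D$, the integers $N_k$ and $n_k$, and the numbers $\delta_{k+1},b_{k+1}$ are given by one of three rules.

\smallskip
\emph{Marking: $k\in\{1,2,4,8,\dots\}$.} Let $\bar v$ be the center of the dyadic subcube of $[0,\theta_0)^D$ of side $\theta_0/k$ containing $v$. Let $s_{k,i}=\kappa_k$ if $v_i\geq\bar v_i$, and $s_{k,i}=-\kappa_k$ otherwise. Set $n_k=0$, $\delta_{k+1}=\delta_k$ and
\[
N_k=\Big\lceil\frac{4B}{c_0\theta_0\kappa_k^2}\Big\rceil,\qquad b_{k+1}=b_k+G(\bar v-\sigma_k)-G(\bar v-\sigma_{k+1}).
\]

\emph{Success: $k$ is not a marking step, and $\varphi_k$ is $k$-good.} Let $i_1<\dots<i_{40}$ be the first elements of $I_k(\varphi_k)$. Let $s_{k,i_l}=2^{l-2}h$, and let the other components of $s_k$ vanish. Set
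\[
n_k=\#I_k(\varphi_k),\qquad N_k=N,\qquad\delta_{k+1}=\delta_k/R,\qquad b_{k+1}=b_k+n_k\theta_k .
\]

\emph{Failure: all other cases.} Set $s_k=0$, $n_k=0$, $N_k=N$, $\delta_{k+1}=\delta_k$, $b_{k+1}=b_k$.

\smallskip
The ratio $\theta_{k+1}/\theta_k$ equals $1/N_k$, $1/Q$ and $1/N$ respectively, so it is at most $1/Q$. Also $|s_k|\leq1/16$. Hence $\sigma:=\lim\sigma_k$ and $b:=\lim b_k$ exist, are Borel functions of $\xi$, and satisfy $|\sigma|\leq\theta_0$ and $|b|\leq1/10$. On $[0,\theta_0]^D$, define
\[
f_{\xi,k}:=b_k+G(\,\cdot-\sigma_k),\qquad f_\xi:=b+G(\,\cdot-\sigma).
\]
Since $G$ is $1$-Lipschitz, we have
\begin{equation}\label{eq:tail}
|f_{\xi,k+1}-f_{\xi,k}-n_k\theta_k|\leq\theta_k/16,\qquad|f_\xi-f_{\xi,k}|\leq2B\theta_k .
\end{equation}
The numbers $\ell_k$ do not depend on $\xi$. The product of the $N_j$ over the marking steps $j<k$ is $\exp O(\log^2k)$, and $N=2^{58}$. Therefore, for some $c>0$,
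\begin{equation}\label{eq:rates}
\ell_k\geq c\,2^{-59k},\qquad\theta_k\leq2^{-18k}.
\end{equation}

\begin{lemma}\label{l:A}
There are a Borel set $A\subset\Omega$ of positive measure and $\lambda>0$ such that, for all $\xi\in A$ and all $k,i$:
\begin{itemize}
\item[(a)] $\|\varphi_{k,i}\|\geq4\kappa_k$;
\item[(b)] $|v_i-\bar v_i|\geq\theta_0\kappa_k$, if $k$ is a marking step;
\item[(c)] $\lambda\delta_k\leq c_0\theta_0\kappa_k^2\theta_k$.
\end{itemize}
\end{lemma}
\begin{proof}
Give $\Omega$ the uniform probability, and fix $(w,v)$. Call $\lfloor N_k\varphi_k\rfloor$ the $k$-th digit. The digits up to the $k$-th determine $\sigma_{k+1}$, and
\[
\varphi_{k+1}=N_k\varphi_k-(\sigma_{k+1}-\sigma_k)w/\ell_{k+1}\pmod{\Z^D}.
\]
If $\varphi$ is uniform, the integer and fractional parts of $N_k\varphi$ are uniform and independent. By induction, $\varphi_k$ is uniform and independent of the earlier digits.

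It follows that (a) fails for some $k,i$ with probability at most $8D\sum_k\kappa_k\leq16D/N$. Condition (b) fails with probability at most $D\sum_{k=2^j}2k\kappa_k\leq4D/N$. Thus (a) and (b) hold on a set of positive measure.

Let $S_k$ be the number of successes before step $k$. The digits are independent, and the marking steps have density zero. By the law of large numbers, almost surely $S_k\geq3k/4$ for large $k$. Then \eqref{eq:rates} gives $\theta_k/\delta_k=\ell_kR^{2S_k}\geq c\,2^k$ for large $k$. So $\inf_k\kappa_k^2\theta_k/\delta_k>0$ almost surely, and it suffices to take $\lambda$ small.
\end{proof}

The next lemma says that the later corrections of the slope do not disturb step $k$.

\begin{lemma}\label{l:zeta}
Let $\xi\in A$ and $\zeta_k:=(\sigma-\sigma_k)/\theta_k$. Then
\begin{equation}\label{eq:inv}
|\zeta_{k,i}|\leq\tfrac12\|\varphi_{k,i}\|\qquad\text{for all }k,i .
\end{equation}
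If step $k$ is a success and $i$ is active, then $|\zeta_{k,i}-s_{k,i}|\leq1/(2N)$.
\end{lemma}
\begin{proof}
It suffices to prove \eqref{eq:inv} for $k\leq j$ with $\sigma_j$ in place of $\sigma$, and to let $j\to\infty$. We use backward induction from $\zeta_j=0$, and the relation $\zeta_k=s_k+(\theta_{k+1}/\theta_k)\zeta_{k+1}$. The inductive hypothesis gives in particular $|\zeta_{k+1}|\leq1/4$.

At a failure, $\zeta_k=\zeta_{k+1}/N$ and $\varphi_{k+1}=N\varphi_k$, so $\|\varphi_{k+1,i}\|\leq N\|\varphi_{k,i}\|$ and the claim follows. At a marking step, $|\zeta_{k,i}|\leq2\kappa_k$, and we use (a). At a success with $s_{k,i}=0$, we have $|\zeta_{k,i}|\leq1/(4Q)$, and we use (i). At a success with $s_{k,i}\neq0$, we have $|\zeta_{k,i}|\leq1/8$, while $\varphi_{k,i}\in\Pi$ gives $\|\varphi_{k,i}\|\geq1/4$.

For the last assertion, $i$ is not active at steps $k+1,k+2,k+3$, so $|s_{k+l,i}|\leq1/N$ for $l=1,2,3$. Hence $|\zeta_{k,i}-s_{k,i}|\leq3/(QN)+1/(4Q^4)\leq1/(2N)$.
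\end{proof}

\subsection{Comparison of two points}

\begin{prop}\label{p:nik}
There is a constant $C$ with the following property. Let $\xi=(w,v,z)$ and $\xi'=(w',v',z')$ belong to $A$, and let $e:=z'-z-\sigma(\xi)(w'-w)$. Then
\begin{equation}\label{eq:nik}
f_\xi(v')-f_{\xi'}(v')\geq\lambda|w'-w|-C|e|^{1/4}.
\end{equation}
If $e=0$ and $\xi\neq\xi'$, the left-hand side is strictly positive.
\end{prop}
\begin{proof}
Primes denote the objects associated with $\xi'$. Say that the points \emph{agree at level $k$} if $(s_j,n_j)=(s'_j,n'_j)$ for all $j<k$, and $|w'-w|\leq\delta_k$. They then have the same $\sigma_k,b_k,\delta_k,\theta_k$. They always agree at level $0$.

\smallskip
\emph{Claim.} Suppose that they agree at level $k$, and that
\begin{equation}\label{eq:small}
|e|\leq\kappa_{k+1}\ell_{k+1}.
\end{equation}
Then either they agree at level $k+1$, or
\begin{equation}\label{eq:drop}
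f_\xi(v')-f_{\xi'}(v')\geq c_0\theta_0\kappa_k^2\theta_k .
\end{equation}

To prove this, put $y:=(w'-w)/\delta_k\in[-1,1]$. We have
\begin{equation}\label{eq:phase}
\varphi'_k=\varphi_k+y\zeta_k+e/\ell_k\pmod{\Z^D}.
\end{equation}

Suppose first that step $k$ is a failure for $\xi$. By \eqref{eq:inv}, \eqref{eq:small} and (a),
\[
N\,|y\zeta_{k,i}+e_i/\ell_k|\leq|\zeta_{k+1,i}|+\kappa_{k+1}<\|\varphi_{k+1,i}\|=\|N\varphi_{k,i}\| .
\]
So $\varphi_k$ and $\varphi'_k$ lie in the same grid cube. The step is a failure for $\xi'$ too, and the points agree at level $k+1$.

Suppose next that step $k$ is a success for $\xi$. By \eqref{eq:small}, \eqref{eq:phase} and Lemma~\ref{l:zeta},
\begin{equation}\label{eq:active}
\|\varphi'_{k,i}-\varphi_{k,i}-ys_{k,i}\|\leq1/N\qquad\text{for all active }i .
\end{equation}
For active $i\notin I_k(\varphi_k)$ we have $s_{k,i}=0$, so (ii) gives $\varphi'_{k,i}\notin\Pi$. Hence $I_k(\varphi'_k)\subseteq I_k(\varphi_k)$. If the inclusion is strict, or if the step is a failure for $\xi'$, then $n'_k\leq n_k-1$. In this case \eqref{eq:tail} yields
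\[
f_\xi(v')-f_{\xi'}(v')\geq\theta_k-\theta_k/8-4B\theta_k/Q\geq\theta_k/2,
\]
which implies \eqref{eq:drop}. Otherwise $(s_k,n_k)=(s'_k,n'_k)$. For $1\leq l\leq40$, both $\varphi_{k,i_l}$ and $\varphi'_{k,i_l}$ then lie in $\Pi$. By \eqref{eq:active}, the number $2^{l-2}hy$ is within $h/8+1/N\leq h/4$ of $h\Z$, that is, $\|2^{l-2}y\|\leq1/4$. Now $|r|\leq1/4$ and $\|2r\|\leq1/4$ together imply $|2r|\leq1/4$. Starting from $r=y/4$, we obtain $|2^{38}y|\leq1/4$. Thus $|w'-w|\leq\delta_k/R=\delta_{k+1}$, and the points agree at level $k+1$.

Finally, let $k$ be a marking step. The earlier marking steps show that $v$ and $v'$ have the same $\bar v$. If $s_k=s'_k$, the points agree at level $k+1$. Otherwise, since $f_{\xi,k+1}$ and $f_{\xi',k+1}$ coincide at $\bar v$,
\[
f_{\xi,k+1}(v')-f_{\xi',k+1}(v')=\sum_{i=1}^D\int_{\bar v_i}^{v'_i}\big(g'(r-\sigma_{k+1,i})-g'(r-\sigma'_{k+1,i})\big)\,dr .
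\]
The terms with $s_{k,i}=s'_{k,i}$ vanish. In each of the others, $\sigma'_{k+1,i}-\sigma_{k+1,i}$ has modulus $2\kappa_k\theta_k$ and the sign of $v'_i-\bar v_i$. By \eqref{eq:g} and (b), such a term is at least $2c_0\theta_0\kappa_k^2\theta_k$. By \eqref{eq:tail}, passing to $f_\xi-f_{\xi'}$ costs at most $4B\theta_k/N_k\leq c_0\theta_0\kappa_k^2\theta_k$. This gives \eqref{eq:drop}, and the claim is proved.

\smallskip
Apply the claim for $k=0,1,\dots$ as long as possible. There are three outcomes.

If the points agree at all levels and \eqref{eq:small} always holds, then $e=0$. Also $w=w'$, since $\delta_k\to0$ by (c), and $v=v'$ by the marking steps. So $\xi=\xi'$ and there is nothing to prove.

If we reach \eqref{eq:drop} at level $k$, the left-hand side of \eqref{eq:nik} is positive, and by (c) it is at least $\lambda\delta_k\geq\lambda|w'-w|$.

If the points agree at level $k$ but \eqref{eq:small} fails, then $e\neq0$, and \eqref{eq:rates} gives $\theta_k\leq C|e|^{1/4}$. Since $|f_\xi-f_{\xi'}|\leq4B\theta_k$ by \eqref{eq:tail}, and $\lambda|w'-w|\leq\theta_k$ by (c), we obtain \eqref{eq:nik} again.
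\end{proof}

\section{A set of cut points of positive measure}

We now transplant $A$ into $M$. Lemma~\ref{l:lusin} in the appendix provides Borel functions $\Lambda_n(x,P)$ which play the role of the constant term of $P$, and which are insensitive to the errors in Lemma~\ref{l:end}. We apply them componentwise. For $q\in M$ with $x\in[0,1)$, define $\xi(q)=(w,v,z)$ by
\[
w:=\Lambda_{18}(x,W),\qquad v:=\Lambda_{18}(x,V),\qquad z:=\Lambda_8(x,\hat Z),\qquad\text{where }\hat Z:=Z-(V-v)w .
\]

Let $K_0$ be the set of points with $\tau\in[0,\frac1{10}]$, $x\in[0,1)$, all non-constant coefficients of $W,V,Z$ in $[0,1]$, and $\xi(q)\in A$. For fixed $x$ and fixed non-constant coefficients, the map from the constant terms of $(W,V,Z)$ to $(w,v,z)$ is triangular, and is a translation in each variable. By Fubini's theorem, $K_0$ has positive measure. Since $|\Lambda_n(x,P)-P(\frac12)|\leq2$, it lies in a bounded set which does not depend on $\chi$.

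\begin{definition}
Fix $0<r_0\leq\theta_0$ with $g'(r_0)\leq\lambda/2$. Let $q\in K_0$ and $\xi=\xi(q)$. We denote by $\gamma_q^\pm$ the integral curve of $Y_{\sigma(\xi)-v,\,\pm r_0}$ which starts at $q$ and stops at $\tau=D+4+b(\xi)$, and by $T_\pm(q)$ its endpoint.
\end{definition}

We have $\gamma_q^-=\iota_q\circ\gamma_q^+$. By Lemma~\ref{l:cal}, both curves have length
\begin{equation}\label{eq:rho}
\rho(q):=D+4-\tau+f_\xi(v)+g(r_0).
\end{equation}
Put $t_*:=D+\frac72$. Then $t_*<\rho(q)\leq D+5$, and at time $t_*$ both curves have passed $\{\tau=D+3\}$. From then on their $W$-components, evaluated at $a=x$, differ by $2r_0$. Hence
\begin{equation}\label{eq:distinct}
\gamma_q^+(t)\neq\gamma_q^-(t)\qquad\text{for }t_*\leq t\leq\rho(q).
\end{equation}

Given $q,q'\in K_0$, a \emph{competitor} is a unit speed horizontal curve $\gamma$ from $q'$ to $T_+(q)$ or $T_-(q)$ with $L(\gamma)\leq\rho(q')$. We write $\xi(q)=(w,v,z)$, $\xi(q')=(w',v',z')$ and $\sigma=\sigma(\xi(q))$. We denote by $(\alpha',\beta')$ the increments of $\gamma$, and by $\varepsilon$ the maximum of $|x(t)-x|$ along $\gamma$, where $x$ is the coordinate of $q$. Our bound on $\eta$ gives $\varepsilon\leq1$.

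\begin{lemma}\label{l:K}
There are a compact set $K=[0,\frac1{10}]\times K'\subset K_0$ of positive measure and a constant $C$, both independent of $\eta$, with the following properties. The maps $\xi$, $\sigma\circ\xi$, $b\circ\xi$ are continuous on $K$. For $q,q'\in K$, every competitor ending at $T_\pm(q)$ satisfies
\begin{gather}
|\alpha'-(\sigma-v')|+|\beta'-(\pm r_0-w'+w)|\leq C\varepsilon^{18},\label{eq:incr}\\
|z'-z-\sigma(w'-w)|\leq C\varepsilon^8.\label{eq:line}
\end{gather}
\end{lemma}
\begin{proof}
Let $(\alpha,\beta)=(\sigma-v,\pm r_0)$. By \eqref{eq:rho} and the bounds on $b$ and $\theta_0$, Lemma~\ref{l:end} applies to the competitor and to $\gamma_q^\pm$, with $\bar x=x$. Equating their endpoints gives
\begin{equation}\label{eq:diff}
\begin{gathered}
W'-W=\beta-\beta'+\mathcal O_{38},\qquad V'-V=\alpha-\alpha'+\mathcal O_{38},\\
Z'-Z=(V+\alpha)(\beta-\beta')+\mathcal O_{38},
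\end{gathered}
\end{equation}
with a constant which is uniform on $K_0$. Moreover $|x'-x|\leq\varepsilon$.

Apply Lemma~\ref{l:lusin} with $n=18$ and this constant. There is a subset $K_1\subset K_0$ of positive measure on which each of $(x,W),(x,V_1),\dots,(x,V_D)$ stays in one piece of the resulting partition. For $q,q'\in K_1$ we get
\[
w'-w=\beta-\beta'+O(\varepsilon^{18}),\qquad v'-v=\alpha-\alpha'+O(\varepsilon^{18}),
\]
which is \eqref{eq:incr}. Together with \eqref{eq:diff}, this gives $V'-v'=V-v+\mathcal O_{18}$. As $V+\alpha=(V-v)+\sigma$, it also gives
\[
\hat Z'-\hat Z=(V-v+\sigma)(w'-w)-(V-v)(w'-w)+\mathcal O_{18}=\sigma(w'-w)+\mathcal O_{18},
\]
with a constant which is uniform on $K_1$.

Apply Lemma~\ref{l:lusin} with $n=8$ and this new constant. The substitution $Z\mapsto\hat Z$ preserves Lebesgue measure. So there is $K_2\subset K_1$ of positive measure on which each $(x,\hat Z_i)$ stays in one piece, and \eqref{eq:line} holds there. None of these restrictions involves $\tau$. Lusin's theorem, applied in the other variables, now provides $K\subset K_2$.
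\end{proof}

\begin{prop}\label{p:rigid}
If $\eta$ is small enough, the following holds for all $q,q'\in K$. Any competitor from $q'$ to $T_\pm(q)$ coincides with $\gamma_{q'}^\pm$. If one exists, then $q'=e^{(\rho(q)-\rho(q'))X_1}(q)$.
\end{prop}
\begin{proof}
Let $\gamma$ be a competitor, and put $\Gamma:=f_{\xi(q)}(v')-f_{\xi(q')}(v')$. By Proposition~\ref{p:nik} and \eqref{eq:line},
\begin{equation}\label{eq:Gamma}
\Gamma\geq\lambda|w'-w|-C\varepsilon^2.
\end{equation}
Since $g$ is even, convex and Lipschitz, \eqref{eq:incr} gives
\[
G(\alpha')\geq G(v'-\sigma)-C\varepsilon^{18},\qquad g(\beta')\geq g(r_0)-\tfrac\lambda2|w'-w|-C\varepsilon^{18}.
\]
Along $\gamma$ we have $\Delta\tau=D+4+b(\xi(q))-\tau'$. Lemma~\ref{l:cal} and \eqref{eq:rho} then yield
\begin{equation}\label{eq:L0}
L_0(\gamma)-\rho(q')\geq\Gamma-\tfrac\lambda2|w'-w|-C\varepsilon^{18}\geq-C'\varepsilon^2 .
\end{equation}
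On the other hand $\int|u_2|\,dt\geq\varepsilon/\eta$, so $L(\gamma)^2\geq L_0(\gamma)^2+\varepsilon^2/\eta^2$ by Minkowski's inequality. Therefore
\[
0\geq L(\gamma)-\rho(q')\geq\Big(\frac1{2(D+5)\eta^2}-C'\Big)\varepsilon^2 .
\]
We fix $\eta$ so that the bracket is positive. Then $\varepsilon=0$.

Now \eqref{eq:Gamma} and \eqref{eq:L0} give $0\geq L_0(\gamma)-\rho(q')\geq\Gamma/2$. By \eqref{eq:line} and the last assertion of Proposition~\ref{p:nik}, this forces $\xi(q')=\xi(q)$. By \eqref{eq:incr}, the increments of $\gamma$ are $(\sigma-v,\pm r_0)$, and both inequalities in \eqref{eq:cal} are equalities. So $\gamma$ is an integral curve of $Y_{\sigma-v,\pm r_0}$, that is, $\gamma=\gamma_{q'}^\pm$. The curve $\gamma_q^\pm$ is an integral curve of the same field with the same endpoint, and this field equals $X_1$ on $\{\tau\leq1\}$. The last assertion follows.
\end{proof}

From now on $\eta$ is fixed as in Proposition~\ref{p:rigid}.

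\begin{theorem}\label{t:cut}
The set $F:=T_+(K)\cup T_-(K)$ is compact. Every point $q$ of the compact set $K$, which has positive Lebesgue measure, has exactly two nearest points in $F$. They are $T_+(q)$ and $T_-(q)=\iota_q(T_+(q))$, and $d(q,F)=\rho(q)$.
\end{theorem}
\begin{proof}
The maps $T_\pm$ are continuous on $K$ by Lemma~\ref{l:K}. By Proposition~\ref{p:rigid}, the only unit speed curves from $q$ to $F$ of length at most $\rho(q)$ are $\gamma_q^+$ and $\gamma_q^-$. Their endpoints are distinct by \eqref{eq:distinct}.
\end{proof}

\section{Non-existence of optimal maps}

Let $\mu$ be the normalized Lebesgue measure on $K$, and define
\[
S_\pm(q):=\gamma_q^\pm(t_*),\qquad\nu:=\tfrac12(S_+)_\sharp\mu+\tfrac12(S_-)_\sharp\mu .
\]
The supports of $\mu$ and $\nu$ are compact and disjoint.

\begin{theorem}\label{t:monge}
Let $\Psi:[0,\infty)\to[0,\infty)$ be increasing and strictly convex, for instance $\Psi(r)=r^2$. For the cost $\Psi\circ d$, the only optimal plan between $\mu$ and $\nu$ is
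\[
\pi_0:=\tfrac12(\mathrm{id},S_+)_\sharp\mu+\tfrac12(\mathrm{id},S_-)_\sharp\mu .
\]
It is not induced by a map, and the Monge problem \eqref{eq:monge} has no solution.
\end{theorem}
\begin{proof}
The function $U:=d(\cdot,F)$ is $1$-Lipschitz. By Theorem~\ref{t:cut}, for $q\in K$,
\[
U(q)=\rho(q),\qquad U(S_\pm(q))=\rho(q)-t_*,\qquad d(q,S_\pm(q))=t_* .
\]
So $\pi_0$ has cost $\Psi(t_*)$. For any plan $\pi$, Jensen's inequality gives
\[
\int\Psi(d)\,d\pi\geq\Psi\Big(\int d\;d\pi\Big)\geq\Psi\Big(\int U\,d\mu-\int U\,d\nu\Big)=\Psi(t_*).
\]
Thus $\pi_0$ is optimal. By strict convexity, any optimal $\pi$ is concentrated on pairs $(q',S_\pm(q))$, with $q,q'\in K$, such that
\[
d(q',S_\pm(q))=t_*=U(q')-U(S_\pm(q)).
\]
For such a pair $\rho(q')=\rho(q)$. A minimizer from $q'$ to $S_\pm(q)$, followed by the rest of $\gamma_q^\pm$, is then a competitor. Proposition~\ref{p:rigid} gives $q'=q$.

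In particular, $S_\pm(q)\in\{S_+(q'),S_-(q')\}$ implies $q'=q$. So $S_\pm(q)\mapsto q$ is a well-defined continuous map on $S_+(K)\cup S_-(K)$. Under an optimal plan, the first coordinate is almost surely the image of the second one by this map. The plan is therefore determined by $\nu$, and equals $\pi_0$. By \eqref{eq:distinct}, $S_+(q)\neq S_-(q)$ for all $q\in K$, so $\pi_0$ is not concentrated on a graph over the first factor. The last assertion follows from the equality of the Monge and Kantorovich infima \cite{Pra}.
\end{proof}

\subsection{An equiregular example}

The growth vector of \eqref{eq:frame} need not be constant. This is remedied by lifting to a free nilpotent group, in the spirit of Rothschild and Stein \cite{RoS}.

\begin{theorem}\label{t:equi}
There is a smooth, complete, equiregular structure of rank $4$ on some $\R^n$ for which Theorem~\ref{t:cut}, except for the reference to $\iota_q$, and Theorem~\ref{t:monge} hold.
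\end{theorem}
\begin{proof}
Let $X_j^0$ be the fields \eqref{eq:frame} with $\chi=0$ and $\eta=1$. They are complete, and they generate a nilpotent Lie algebra. Indeed, a bracket with three entries from $\{X_3^0,X_4^0\}$ vanishes, and bracketing with $X_1^0$ or $X_2^0$ lowers the degree in $(\tau,x)$. By Palais' theorem \cite{Pal}, a finite-dimensional Lie algebra generated by complete vector fields integrates to a group action. Here the action is transitive by Lemma~\ref{l:horm}. We obtain a free nilpotent group $\FF\simeq\R^n$, with left-invariant generators $\tilde X_1,\dots,\tilde X_4$, and a surjective submersion $\Phi:\FF\to M$ sending $\tilde X_j$ to $X_j^0$.

Choose a closed Carnot--Carath\'eodory ball $\mathcal B\subset\FF$ such that the image of its interior contains $K_0$ for every choice of $\chi$. Let $\mathcal B'$ be the concentric ball with radius increased by $D+6$. For $j=3,4$, choose a compactly supported field $\tilde E_j$ on $\FF$ which projects to $X_j-X_j^0$ on $\mathcal B'$. For $0<\omega\leq1$, consider the frame
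\[
\tilde X_1,\qquad\eta\tilde X_2,\qquad\tilde X_3+\omega\tilde E_3,\qquad\tilde X_4+\omega\tilde E_4 .
\]
Take a graded basis of the Lie algebra of $\FF$ made of iterated brackets. For small $\omega$, independently of $\eta$, the same brackets of the new frame form a basis at every point. The new frame then has the growth vector of the free group, which is the largest possible one, so it is equiregular. It is complete, being left-invariant outside a compact set. By Gronwall's lemma we may also assume that, for all $\eta\leq1$, its horizontal curves of length at most $D+5$ starting in $\mathcal B$ stay in $\mathcal B'$.

Fix such an $\omega$, and carry out the construction on $M$ with $\omega\chi$ in place of $\chi$. This determines $K$ and $\eta$. On $\mathcal B'$, the new frame projects to \eqref{eq:frame}. The compact set $\tilde K:=\mathcal B\cap\Phi^{-1}(K)$ has positive measure. From each of its points, lift the two curves $\gamma^\pm$, keeping their controls. A competitor in $\FF$ projects to a competitor in $M$ with the same control. By uniqueness for ordinary differential equations, Proposition~\ref{p:rigid} therefore holds for the lifted curves. They depend continuously on the initial point and satisfy \eqref{eq:distinct}. Nothing else was used in the proofs of Theorems~\ref{t:cut} and~\ref{t:monge}.
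\end{proof}

\section{Closing remarks and open problems}

\subsection{Uniqueness}
The uniqueness part of the Brenier--McCann theorem fails on $M$ as well. The maps $T_\pm$ do not depend on $\tau$. For any Borel set $J\subset[0,\frac1{10}]$ of measure $\frac1{20}$, consider the map equal to $T_+$ for $\tau\in J$ and to $T_-$ otherwise. It pushes $\mu$ to $\frac12(T_+)_\sharp\mu+\frac12(T_-)_\sharp\mu$. It is optimal for $d^2$, since it sends each point to a nearest point of $F$.

\subsection{Rank}
The fourth vector field serves only to make $\iota_q$ an isometry. One can replace $X_3,X_4$ by the single field $X_3+E_0(\chi_0(\tau)+\tau^D(a-x)^{38})$, and use its control in the definition of both $\alpha$ and $\beta$. Since the $\chi_i$ have disjoint supports, the same proofs give examples of rank $3$. We do not know a smooth example of rank $2$, nor the least possible dimension.

\subsection{Analytic structures}
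Lemma~\ref{l:end} relies on the fact that $V$ is frozen, up to high order, while $W$ moves. We achieved this with cut-off functions. Our construction therefore does not decide the Monge problem for general real-analytic structures, or for Carnot groups of higher step.

\subsection{Other costs and targets}
Strict convexity of $\Psi$ was used to distinguish the points of $K$ on the same $\tau$-line, so we make no claim of non-existence for the cost $d$. It would also be interesting to know whether optimal maps can fail to exist when both measures are absolutely continuous.

\appendix

\section{A stable substitute for the constant term}

The following lemma is close in spirit to Alberti's Lusin-type theorem for gradients \cite{Alb}: a non-integrable relation can be integrated to high order on a set of positive measure.

\begin{lemma}\label{l:lusin}
Let $n\geq2$ and $j\geq1$. There is a Borel function $\Lambda_n:[0,1)\times\Pol_j\to\R$, with
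\[
\Lambda_n(x,P+r)=\Lambda_n(x,P)+r\quad(r\in\R),\qquad|\Lambda_n(x,P)-P(\tfrac12)|\leq2,
\]
and with the following property. For every $C_0>0$, a subset of full measure of $[0,1)\times\Pol_j$ is partitioned into countably many Borel pieces. If $(x,P)$ and $(x',P')$ lie in the same piece, and for some $r\in\R$ and $\varepsilon\in[0,1]$
\begin{equation}\label{eq:hyp}
|x'-x|\leq\varepsilon,\qquad|P'(a)-P(a)-r|\leq C_0(|a-x|+\varepsilon)^{2n+2}\quad\text{for all }a\in[0,1],
\end{equation}
then $|\Lambda_n(x',P')-\Lambda_n(x,P)-r|\leq C\varepsilon^n$, where $C$ depends only on $C_0$ and $n$. Here $P'$ denotes a second polynomial, not a derivative.
\end{lemma}
\begin{proof}
Let $x_k$ be the center of the half-open dyadic interval of length $2^{-k}$ containing $x$. Put $h_k:=4^{-nk}$ and $\Delta_k:=P(x_{k+1})-P(x_k)$, and let $J_k:=h_k\lfloor\Delta_k/h_k\rfloor$. Define
\[
\Lambda_n(x,P):=P(\tfrac12)+\sum_{k\geq0}(\Delta_k-J_k).
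\]
The first two properties are clear. Moreover, for every $l\geq0$,
\begin{equation}\label{eq:trunc}
\Big|\Lambda_n(x,P)-P(x_l)+\sum_{k<l}J_k\Big|\leq2h_l .
\end{equation}

For almost every $(x,P)$ there is a least $k_0\geq0$ such that $2^{k_0}\geq2^{2n+3}C_0$ and
\begin{equation}\label{eq:far}
\dist(x,2^{-k}\Z)>4^{-k},\qquad\dist(\Delta_k,h_k\Z)>2^{-k}h_k\qquad\text{for all }k\geq k_0 .
\end{equation}
Indeed, the first condition fails for a set of $x$ of measure $O(2^{-k})$. For $k\geq1$, the number $\Delta_k$ is an affine function of the linear coefficient of $P$, with slope of modulus $2^{-k-2}\geq h_k$. So the second condition fails on a set of measure $O(2^{-k})$ in each unit interval of that coefficient. The Borel--Cantelli lemma gives the assertion. We partition according to the values of $k_0$, $x_{k_0}$ and $J_0,\dots,J_{k_0-1}$.

Take two points in one piece which satisfy \eqref{eq:hyp}. We may assume $\varepsilon>0$, since \eqref{eq:hyp} persists when $\varepsilon$ increases. Let $l\geq k_0$ be the least integer with $4^{-l-1}\leq\varepsilon$. For $k_0<k\leq l$ we have $\varepsilon<4^{-k}$, so \eqref{eq:far} gives $x'_k=x_k$ for all $k\leq l$. For $k_0\leq k<l$, \eqref{eq:hyp} gives
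\[
|\Delta'_k-\Delta_k|\leq2C_0\,2^{(1-k)(2n+2)}\leq2^{-k}h_k .
\]
Hence $J'_k=J_k$ for all $k<l$. By \eqref{eq:hyp} and \eqref{eq:trunc},
\[
|\Lambda_n(x',P')-\Lambda_n(x,P)-r|\leq C_0(2^{-l}+\varepsilon)^{2n+2}+4h_l .
\]
Since $4^{-l}\leq4\varepsilon$, the right-hand side is at most $C\varepsilon^n$.
\end{proof}

\end{document}
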